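\documentclass{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\Tm}{\mathsf T}
\DeclareMathOperator{\dv}{div}

\title[Scattering for defocusing ZK on $\R^3$]{Large data scattering for the defocusing modified and generalized Zakharov--Kuznetsov equations on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing Zakharov--Kuznetsov equation $\partial_tu+\partial_x\Delta u=\partial_x(|u|^\alpha u)$ in three space dimensions, for $\frac{13}{7}<\alpha<4$. This range contains the modified equation, $\alpha=2$. We show that every $H^1$ solution scatters, with no condition of size, symmetry or decay. The proof follows the concentration-compactness \& rigidity scheme. The minimal element is excluded by a Morawetz estimate whose multiplier depends only on the two transverse variables, and is built from the trajectory of the solution by a planar covering lemma.
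\end{abstract}

\maketitle

\section{Introduction}

This paper deals with real-valued solutions of the initial value problem
\begin{equation}\label{ZK}
\left\{\begin{aligned}
\partial_tu+\partial_x\Delta u&=\partial_x(|u|^{\alpha}u),\qquad (t,x,y)\in\R\times\R\times\R^2,\\
u(0,x,y)&=\varphi(x,y)\in H^1(\R^3),
\end{aligned}\right.
\end{equation}
where $\Delta=\partial_x^2+\Delta_y$. The sign of the nonlinearity is the defocusing one. The equation is $L^2$-critical for $\alpha=\frac43$ and $H^1$-critical for $\alpha=4$, and we assume $\frac{13}7<\alpha<4$. The main example is $\alpha=2$, the modified Zakharov--Kuznetsov equation. Our question is whether all solutions of finite energy become free waves for large times.

The quadratic model was derived by Zakharov and Kuznetsov \cite{ZK} for waves in a magnetized plasma. For the Cauchy problem in $\R^3$ we refer to Linares and Saut \cite{LS}, Ribaud and Vento \cite{RV} and, in the cubic case, Gr\"unrock \cite{G1}. Scattering for \emph{small} data is known in several settings. It is due to Kinoshita \cite{Kin} for the modified equation in dimension $d\geq3$, to Gr\"unrock \cite{G2} for higher integer powers, and to Herr and Kinoshita \cite{HK} for the quadratic equation in high dimensions. For the plane see \cite{FLP,CK}. Segata \cite{Seg} constructs solutions of the quadratic equation with a prescribed large final state. For arbitrary large initial data there are local decay results \cite{MMPP,Mun}, but we know of no scattering theorem in the literature for an equation of this type.

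More is known in one dimension, where \eqref{ZK} is the generalized KdV equation. Large data scattering was proved there by Dodson \cite{Dod} and by Farah, Linares, Pastor and Visciglia \cite{FLPV}. Both works rely on Tao's monotonicity formula \cite{Tao}, which compares the centres of mass and of energy. For free waves, this formula expresses that the group speed $3\xi^2$ and the energy weight $\xi^2$ are positively correlated. In higher dimensions these become $3\xi^2+|\eta|^2$ and $\xi^2+|\eta|^2$, whose correlation can be negative. A different source of monotonicity is therefore needed.

We take it from the work of Forcella and Hari \cite{FH} on the Klein--Gordon equation on $\R^d\times\mathbb T$. They construct a minimal non-scattering solution by the method of Kenig and Merle \cite{KM}. They then exclude it with a multiplier of Nakanishi \cite{Nak} that ignores all space variables but one. We also discard the direction in which no monotonicity is available, here $x$, and use vector fields $\phi(y)$. Transverse identities of this kind are familiar for KP equations \cite{dBS}. They were used for scattering by Pausader \cite{Pau}, in a direction orthogonal to the conserved momentum; see also \cite{IKN}.

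For \eqref{ZK} the transverse momentum $\int u\,\partial_x^{-1}\nabla_yu$ is not defined on $H^1$. Hence it neither selects a direction nor controls the drift of the minimal solution. We remove from it the frequencies $|\xi|\leq\delta$, and show that on a time interval of length $T$ the resulting identity has errors
\[
o(\delta^{-1})\|\phi\|_{L^\infty}+O(\delta T)\|\phi\|_{L^\infty}.
\]
The main term has size $T$, so the identity is useful when $\|\phi\|_{L^\infty}\lesssim\sqrt T$. However, the solution may travel a distance comparable to $T$. The point is that any planar path of length $T$ lies in $O(\sqrt T)$ Lipschitz strips of bounded width. This gives a Lipschitz field of size $\sqrt T$ with positive divergence along the whole path. The covering fact is not ours. It goes back to Erd\H os and Szekeres \cite{ES}, and Alberti, Cs\"ornyei and Preiss \cite{ACP} used it to construct non-differentiable Lipschitz maps.

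Let $U(t)=e^{-t\partial_x\Delta}$ be the free group. The space $X$ in our main result is the Strichartz space defined in \eqref{X}, and $\En$ is the sum of the energy and half of the mass, see \eqref{energy}.

\begin{theorem}\label{main}
Let $\frac{13}{7}<\alpha<4$ and $\varphi\in H^1(\R^3)$. Then \eqref{ZK} has a unique global solution $u\in C(\R;H^1)$ belonging to $X(I)$ for every bounded interval $I$. It satisfies $\|u\|_{X(\R)}\leq\Lambda(\En(\varphi))$ for some nondecreasing finite function $\Lambda$. Moreover, there exist $\varphi^\pm\in H^1(\R^3)$ such that
\begin{equation}\label{scatt}
\lim_{t\to\pm\infty}\|u(t)-U(t)\varphi^\pm\|_{H^1(\R^3)}=0.
\end{equation}
\end{theorem}

\begin{remark}
The theorem covers both integer values $\alpha=2,3$ lying between the two critical exponents. The lower bound $\frac{13}7$ comes from the linear estimates of Section \ref{sec:str}, and we do not claim that it is optimal. The rigidity argument needs two transverse variables and the defocusing sign, so the planar equation and the focusing equation are not treated here.
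\end{remark}

\subsection{Outline of the paper}
Section \ref{sec:str} contains global Strichartz estimates, global existence and small data scattering. The norms are chosen away from all endpoints. As a result, the profile decomposition of Section \ref{sec:prof} involves only translations. In Section \ref{sec:crit} we construct the minimal non-scattering solution, and in Section \ref{sec:rig} we exclude it. The covering lemma and the dispersive bounds are proved in two appendices.

\subsection{Notations}
We write $z=(x,y)$, $f(u)=|u|^\alpha u$ and $\langle\lambda\rangle=1+|\lambda|$. The dual variable of $z$ is $k=(\xi,\eta)$, so that $U(t)$ has symbol $e^{it\omega}$ with $\omega=\xi(\xi^2+|\eta|^2)$. The real $L^2(\R^3)$ pairing is $\langle\cdot,\cdot\rangle$, and $p'$ is the conjugate exponent of $p$. In $L^q_xL^r_{yt}$ the inner norm is taken in $(y,t)$.

For dyadic $\lambda$, $P_\lambda$ is the smooth Littlewood--Paley projection to $\lambda/2\leq|k|\leq2\lambda$. We set $\tilde P_\lambda=P_{\lambda/2}+P_\lambda+P_{2\lambda}$ and $P_{\leq\lambda}=\sum_{\lambda'\leq\lambda}P_{\lambda'}$. Fix an even $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. We denote by $Q_\delta$ the multiplier with symbol $\chi(\xi/\delta)$, and $\Pi_\delta=1-Q_\delta$.

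Finally, we shall use the conserved quantities $\|u\|_{L^2}$ and
\begin{equation}\label{energy}
\En(u)=\frac12\|u\|_{H^1}^2+\frac1{\alpha+2}\|u\|_{L^{\alpha+2}}^{\alpha+2}.
\end{equation}

\section{Strichartz estimates}\label{sec:str}

Since $\frac{13}7<\alpha<4$, we can fix $a\in(\frac72,4)$ such that
\begin{equation}\label{a}
3-\frac4a<\alpha<7-\frac{12}a .
\end{equation}
Define $q,r,m$ by
\[
\frac\alpha q=1-\frac1a,\qquad \frac\alpha r=\frac12-\frac1a,\qquad m=(\alpha+1)a'.
\]
For an interval $I$, with all norms taken on $I\times\R^3$, we put
\begin{equation}\label{X}
\begin{aligned}
\|u\|_{X(I)}&=\|u\|_{L^q_xL^r_{yt}}+\|u\|_{L^m}+\|u\|_{L^{2\alpha+2}}+\|\partial_xu\|_{L^a},\\
\|F\|_{N(I)}^2&=\|\partial_xF\|_{L^1_xL^2_{yt}}^2+\|F\|_{L^{a'}}^2 .
\end{aligned}
\end{equation}
The third norm in $X$ serves only to ensure that $f(u)\in L^2(I\times\R^3)$. From \eqref{a} we get
\begin{equation}\label{exps}
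\frac1q+\frac1r<\frac12,\qquad 0<\frac32-\frac1q-\frac5r<1,\qquad 4<m<12,\qquad 4<2\alpha+2<12.
\end{equation}

Let $p_0>2$ and $p_1<\infty$ be the smallest and the largest of $q,r,m,2\alpha+2,a$. For disjoint intervals $I_j\subset I$, Minkowski's inequality gives
\begin{equation}\label{sub}
\begin{gathered}
\sum_j\|F\|_{N(I_j)}^2\leq\|F\|_{N(I)}^2,\qquad
\sum_j\|u\|_{X(I_j)}^{p_1}\lesssim\|u\|_{X(I)}^{p_1},\\
\Big\|\sum_j\mathbf 1_{I_j}u_j\Big\|_{X(I)}^{p_0}\lesssim\sum_j\|u_j\|_{X(I_j)}^{p_0}.
\end{gathered}
\end{equation}
By dominated convergence, finite $X(I)$ and $N(I)$ norms depend continuously on the endpoints of $I$.

\begin{theorem}[Strichartz estimates]\label{thm:str}
There is $\sigma_0>0$ such that
\begin{equation}\label{hom}
\|P_\lambda U(t)\varphi\|_{X(\R)}\lesssim\min(\lambda,\lambda^{-1})^{\sigma_0}\|\varphi\|_{H^1}.
\end{equation}
In particular $\|U(t)\varphi\|_{X(\R)}\lesssim\|\varphi\|_{H^1}$. If $t_0\in\overline I$, possibly $t_0=\pm\infty$, then $w(t)=\int_{t_0}^tU(t-s)\partial_xF(s)\,ds$ belongs to $C(I;H^1)$ and
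\begin{equation}\label{inhom}
\|w\|_{L^\infty(I;H^1)}+\|w\|_{X(I)}\lesssim\|F\|_{N(I)}.
\end{equation}
\end{theorem}

\begin{remark}
Norms with time inside, combined with local smoothing, were introduced for KdV in \cite{KPV} and used for Zakharov--Kuznetsov equations in \cite{Fam,RV}. Here $\partial_xu$ disperses faster than $u$. This is what leaves room in \eqref{exps} when $\alpha=2$.
\end{remark}

\begin{theorem}[Global existence and small data scattering]\label{thm:small}
The following hold.
\begin{enumerate}
\item For each $\varphi\in H^1$, \eqref{ZK} has a unique solution $u\in C(\R;H^1)$ lying in $X(I)$ for all bounded $I$. It conserves $\|u\|_{L^2}$ and $\En(u)$, and the map $(t,\varphi)\mapsto u(t)$ is continuous.
\item There is $\eps_0>0$ such that, if $0\in I$ and $\|U(t)\varphi\|_{X(I)}\leq\eps_0$, then $\|u\|_{X(I)}\leq2\|U(t)\varphi\|_{X(I)}$.
\item If $\|u\|_{X(\R)}<\infty$, then \eqref{scatt} holds.
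\item For each $\psi\in H^1$ and each sign, there is a global solution $v$ with $\|v(t)-U(t)\psi\|_{H^1}\to0$ as $t\to\pm\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:str}]
\textbf{Step 1.} We claim that
\begin{align}
\|P_\lambda U(t)\varphi\|_{L^{\tilde q}_xL^{\tilde r}_{yt}}&\lesssim\lambda^{\frac32-\frac1{\tilde q}-\frac5{\tilde r}}\|\varphi\|_{L^2}&&\text{if }\ \tfrac1{\tilde q}+\tfrac1{\tilde r}<\tfrac12,\label{d1}\\
\|\partial_xP_\lambda U(t)\varphi\|_{L^b(\R^4)}&\lesssim\lambda^{\frac52-\frac6b}\|\varphi\|_{L^2}&&\text{if }\ b>\tfrac72.\label{d2}
\end{align}
By scaling we may take $\lambda=1$. The $TT^*$ operator is the space-time convolution with the kernel $K$ of $P_1^2U(t)$, respectively of $-\partial_x^2P_1^2U(t)$. Lemma \ref{lem:decay}(1),(2) gives $|K|\lesssim\langle t\rangle^{-\beta}$, with any $\beta<1$ in the first case and $\beta=\frac43$ in the second. For $|x|\geq C|t|$, integration by parts in $\xi$ gives rapid decay in $x$. Hence $|K|\lesssim\langle x\rangle^{-\beta}$ everywhere.

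Fix $x$ and change variables from $\xi$ to $\tau=\omega(\xi,\eta)$. Since
\begin{equation}\label{jac}
\partial_\xi\omega=3\xi^2+|\eta|^2\geq|k|^2,
\end{equation}
convolution in $(y,t)$ with $K(\cdot,x,\cdot)$ is a bounded Fourier multiplier, uniformly in $x$. By interpolation it maps $L^{\tilde r'}_{yt}$ to $L^{\tilde r}_{yt}$ with norm $O(\langle x\rangle^{-\beta(1-2/\tilde r)})$. Young's inequality in $x$ applies when $\tilde q\geq2$ and $\beta(1-2/\tilde r)>2/\tilde q$. This proves \eqref{d1} and \eqref{d2}.

For each of the four norms in $X$, the power of $\lambda$ lies in $(0,1)$, by \eqref{exps} and $\frac72<a<4$. As $\|\tilde P_\lambda\varphi\|_{L^2}\lesssim\langle\lambda\rangle^{-1}\|\varphi\|_{H^1}$, we obtain \eqref{hom}.

\textbf{Step 2.} The same change of variables and Plancherel's theorem give the smoothing estimate $\|\nabla U(t)\varphi\|_{L^\infty_xL^2_{yt}}\lesssim\|\varphi\|_{L^2}$. Summing \eqref{d2} gives $\|\partial_xP_{\leq1}U(t)\varphi\|_{L^a}\lesssim\|\varphi\|_{L^2}$. The duals of these two bounds control, respectively, the gradient and the low frequencies in
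\begin{equation}\label{dual}
\Big\|\int_IU(-s)\partial_xF(s)\,ds\Big\|_{H^1}\lesssim\|F\|_{N(I)}.
\end{equation}
This yields the continuity of $w$ and the first bound in \eqref{inhom}.

\textbf{Step 3.} For the second bound we use the argument of Christ and Kiselev \cite{CKi}, in the mixed norm form of \cite{MR}. We may assume $t_0=\inf I$ and $\|F\|_{N(I)}=1$. Bisecting repeatedly, split $I$ into consecutive intervals $I_{n,1},\dots,I_{n,2^n}$ on each of which $t\mapsto\|F\|^2_{N((t_0,t))}$ increases by $2^{-n}$. By \eqref{sub}, $\|F\|_{N(I_{n,j})}\leq2^{-n/2}$. We have
\[
w(t)=\sum_{n\geq1}\sum_{j=1}^{2^{n-1}}\mathbf 1_{I_{n,2j}}(t)\,U(t)\int_{I_{n,2j-1}}U(-s)\partial_xF(s)\,ds .
\]
By \eqref{hom}, \eqref{dual} and \eqref{sub}, the $n$-th term has $X$ norm $O(2^{n/p_0-n/2})$. This is summable since $p_0>2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
We have $|f(u)-f(v)|\lesssim(|u|+|v|)^\alpha|u-v|$ and
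\[
|\partial_x(f(u)-f(v))|\lesssim|u|^\alpha|\partial_x(u-v)|+(|u|+|v|)^{\alpha-1}|u-v||\partial_xv|.
\]
The exponents $q,r,m$ were chosen so that H\"older's inequality gives
\begin{equation}\label{nl}
\|f(u)-f(v)\|_{N(I)}\lesssim\big(\|u\|_{X(I)}+\|v\|_{X(I)}\big)^\alpha\|u-v\|_{X(I)}.
\end{equation}
With Theorem \ref{thm:str}, a contraction in $X(I)$ gives a solution whenever $\|U(t)\varphi\|_{X(I)}\leq\eps_0$. It also gives the bound in (2), uniqueness, and Lipschitz dependence on the data.

Let $h=P_\lambda U(t)\varphi$. From $\sup_{|t|\leq1}|h|\leq|h(0)|+\int_{-1}^1|\partial_th|\,dt$ and Bernstein's inequality we get $\|h\|_{X([-T,T])}\leq C_\lambda T^{1/p_1}\|\varphi\|_{L^2}$ for $T\leq1$. Together with \eqref{hom}, this shows that the time of existence depends only on $\|\varphi\|_{H^1}$.

To justify the conservation laws, let $P=P_{\leq\lambda}$ and replace $f(u)$ by $Pf(Pu)$. The operators $P$ are uniformly bounded on $X$ and $N$, and converge strongly to the identity. So the modified problems have solutions on a common interval, and these converge to $u$ in $C(I;H^1)\cap X(I)$ as $\lambda\to\infty$. Their nonlinear terms have compact frequency support. A direct computation then shows that they conserve $\|u\|_{L^2}$ and $\frac12\|u\|_{H^1}^2+\frac1{\alpha+2}\|Pu\|_{L^{\alpha+2}}^{\alpha+2}$. Passing to the limit and iterating the local result, we obtain (1).

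If $u\in X(\R)$, then $f(u)\in N(\R)$, and \eqref{dual} shows that $U(-t)u(t)$ converges in $H^1$ as $t\to\pm\infty$. This is (3). For (4), solve $v(t)=U(t)\psi+\int_{\pm\infty}^tU(t-s)\partial_xf(v)\,ds$ on a half-line where $U(t)\psi$ is small in $X$, and extend $v$ by (1).
\end{proof}

\section{Profile Decomposition Theorem}\label{sec:prof}

This section and the next adapt the scheme of \cite{KM,FH} to the space $X$. For a bounded sequence $(w_n)$ in $H^1$, let $\mu(w_n)$ be the supremum of $\|\psi\|_{H^1}$ over all weak limits $\psi$ of subsequences of $(U(t_n)w_n)(\cdot+z_n)$, where $(t_n,z_n)\in\R\times\R^3$ is arbitrary.

\begin{lemma}\label{lem:inv}
Given $A,\eps>0$, there is $\mu_0>0$ with the following property. If $\|w_n\|_{H^1}\leq A$ and $\mu(w_n)\leq\mu_0$, then $\limsup_n\|U(t)w_n\|_{X(\R)}\leq\eps$.
\end{lemma}

\begin{proof}
By \eqref{hom}, it suffices to treat $h_n=P_\lambda U(t)w_n$ for finitely many $\lambda$. The values of $h_n$ and $\partial_xh_n$ at $(t_n,z_n)$ are pairings of $(U(t_n)w_n)(\cdot+z_n)$ with fixed Schwartz functions. Therefore
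\[
\limsup_n\big(\|h_n\|_{L^\infty(\R^4)}+\|\partial_xh_n\|_{L^\infty(\R^4)}\big)\leq C_\lambda\,\mu(w_n).
\]
The conditions in \eqref{d1} and \eqref{d2} are strict. They remain true when the exponents of $X$ are multiplied by some $\theta<1$ close to $1$. H\"older's inequality then gives $\limsup_n\|h_n\|_{X(\R)}\leq C_\lambda A^\theta\mu(w_n)^{1-\theta}$.
\end{proof}

\begin{theorem}[Linear Profile Decomposition]\label{thm:prof}
Let $(\varphi_n)$ be bounded in $H^1$. Along a subsequence, there are $J^*\in\{0,1,\dots,\infty\}$, nonzero profiles $\psi^j\in H^1$ and parameters $(t_n^j,z_n^j)$ such that, for every finite $J\leq J^*$,
\[
\varphi_n=\sum_{j=1}^J\big(U(-t_n^j)\psi^j\big)(\cdot-z_n^j)+w_n^J .
\]
For each $j$, either $t_n^j\equiv0$ or $t_n^j\to\pm\infty$. Moreover,
\begin{gather}
|t_n^j-t_n^l|+|z_n^j-z_n^l|\to\infty\qquad(j\neq l),\label{orth}\\
\lim_{J\to J^*}\limsup_{n\to\infty}\|U(t)w_n^J\|_{X(\R)}=0,\label{rem}\\
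\En(\varphi_n)=\sum_{j=1}^J\En\big(U(-t_n^j)\psi^j\big)+\En(w_n^J)+o(1).\label{pyth}
\end{gather}
\end{theorem}

\begin{proof}
Set $w_n^0=\varphi_n$, and suppose that $w_n^{J-1}$ has been constructed. If $\mu(w_n^{J-1})=0$, we stop. Otherwise we pass to a subsequence along which
\[
\big(U(t_n^J)w_n^{J-1}\big)(\cdot+z_n^J)\rightharpoonup\psi^J,\qquad\|\psi^J\|_{H^1}\geq\tfrac12\mu(w_n^{J-1}).
\]
We may assume that $t_n^J$ has a limit in $[-\infty,\infty]$. If the limit $\bar t$ is finite, we replace $(t_n^J,\psi^J)$ by $(0,U(-\bar t)\psi^J)$. Subtracting the new profile defines $w_n^J$, and $(U(t_n^J)w_n^J)(\cdot+z_n^J)\rightharpoonup0$. Hence
\[
\|w_n^{J-1}\|_{H^1}^2=\|\psi^J\|_{H^1}^2+\|w_n^J\|_{H^1}^2+o(1).
\]
The potential energy splits as well. For $t_n^J\equiv0$ this follows from Rellich's theorem and the Brezis--Lieb lemma \cite{BL}. For $|t_n^J|\to\infty$ the profile tends to zero in $L^{\alpha+2}$, by Lemma \ref{lem:decay}(4). This proves \eqref{pyth}.

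If the construction does not stop, then $\sum_j\|\psi^j\|_{H^1}^2<\infty$, so $\mu(w_n^J)\to0$ as $J\to\infty$. In both cases Lemma \ref{lem:inv} and a diagonal extraction give \eqref{rem}.

We may assume that each difference of parameters either converges or tends to infinity. Let $J$ be the first index for which \eqref{orth} fails for some $j<J$. Apply $U(t_n^j)$ and translate by $z_n^j$. Then $w_n^j$ tends weakly to zero. So do the profiles of index strictly between $j$ and $J$, by Lemma \ref{lem:decay}(4), and hence so does $w_n^{J-1}$. Since the parameters of index $j$ and $J$ differ by a convergent sequence, $\psi^J=0$. This is a contradiction.
\end{proof}

\section{The critical element}\label{sec:crit}

Let
\[
\Lambda(e)=\sup\{\|u\|_{X(\R)}:\ u\text{ solves \eqref{ZK}},\ \En(u)\leq e\},\qquad \En_c=\sup\{e:\ \Lambda(e)<\infty\}.
\]
By Theorem \ref{thm:small} we have $\En_c>0$, and Theorem \ref{main} reduces to $\En_c=\infty$. From now on we assume that $\En_c<\infty$. We first record a perturbation lemma.

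\begin{lemma}\label{lem:pert}
For each $A>0$ there are $\eps(A),C(A)>0$ with the following property. Let $0\in I$, let $u$ solve \eqref{ZK}, and let $v\in C(I;H^1)$ solve $\partial_tv+\partial_x\Delta v=\partial_x(f(v)+G)$. If
\[
\|v\|_{X(I)}\leq A,\qquad\|G\|_{N(I)}+\|U(t)(u(0)-v(0))\|_{X(I)}\leq\eps\leq\eps(A),
\]
then $\|u-v\|_{X(I)}\leq C(A)\eps$.
\end{lemma}

\begin{proof}
We consider $t\geq0$; the case $t\leq0$ is the same. By \eqref{sub}, we can split $I\cap[0,\infty)$ into consecutive intervals $I_j$ on which $\|v\|_{X(I_j)}$ is below a small absolute constant. Their number depends only on $A$. Put $b_j=\|u-v\|_{X(I_j)}$. By \eqref{inhom} and \eqref{nl},
\[
b_j\lesssim\eps+\sum_{l\leq j}\big(\|v\|_{X(I_l)}+b_l\big)^\alpha b_l .
\]
A continuity argument in the right endpoint of $I_j$, and induction on $j$, give $b_j\leq C^j\eps$.
\end{proof}

\begin{prop}\label{prop:PS}
Let $u_n$ be solutions with $\limsup_n\En(u_n)\leq\En_c$, whose norms in $X([0,\infty))$ and in $X((-\infty,0])$ both tend to infinity (infinite values are allowed). Then, up to translations, a subsequence of $u_n(0)$ converges in $H^1$.
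\end{prop}

\begin{proof}
Apply Theorem \ref{thm:prof} to $u_n(0)$. By Theorem \ref{thm:small}, there are global solutions $v^j$ with
\[
\|v^j(-t_n^j)-U(-t_n^j)\psi^j\|_{H^1}\to0 .
\]
By \eqref{pyth}, $\sum_{j\leq J}\En(v^j)+\limsup_n\En(w_n^J)\leq\En_c$.

\emph{Case 1: $\En(v^j)<\En_c$ for all $j$.} Each $v^j$ lies in $X(\R)$, and $\|v^j\|_{X(\R)}^2\lesssim\En(v^j)$ for large $j$. Hence $\sum_j\|v^j\|^2_{X(\R)}<\infty$. Let
\[
v_n^j(t,z)=v^j(t-t_n^j,z-z_n^j),\qquad V_n^J=\sum_{j\leq J}v_n^j .
\]
In each norm of \eqref{X}, approximate $v^j$, or $\partial_xv^j$, by a compactly supported function. By \eqref{orth}, the translates have disjoint supports for large $n$. All exponents are larger than $2$, so Minkowski's inequality gives
\[
\limsup_n\|V_n^J\|_{X(\R)}^2\lesssim\sum_j\|v^j\|_{X(\R)}^2,
\]
uniformly in $J$. The function $V_n^J$ solves the equation with error $G_n^J=\sum_{j\leq J}f(v_n^j)-f(V_n^J)$, and
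\[
|G_n^J|\leq C_J\sum_{j\neq l}|v_n^j|^\alpha|v_n^l|,\qquad
|\partial_xG_n^J|\leq C_J\sum_{j\neq l}\big(|v_n^l|^\alpha+|v_n^j|^{\alpha-1}|v_n^l|\big)|\partial_xv_n^j| .
\]
The same approximation and H\"older's inequality show that $\|G_n^J\|_{N(\R)}\to0$ for fixed $J$. Finally, $u_n(0)-V_n^J(0)=w_n^J+o(1)$ in $H^1$. By \eqref{rem}, Lemma \ref{lem:pert} applies for a suitable $J$ and all large $n$. It bounds $u_n$ in $X(\R)$, contrary to the assumption.

\emph{Case 2: $\En(v^j)=\En_c$ for some $j$.} There is then exactly one profile, and $w_n^1\to0$ in $H^1$. If $t_n^1\to+\infty$, then $\|U(t)u_n(0)\|_{X((-\infty,0])}\to0$, which contradicts the assumption by Theorem \ref{thm:small}(2). The case $t_n^1\to-\infty$ is symmetric. Thus $t_n^1\equiv0$, and $u_n(0,\cdot+z_n^1)\to\psi^1$.
\end{proof}

We now construct the critical element. Choose solutions with $\En(u_n)\leq\En_c+\frac1n$ and $\|u_n\|_{X(\R)}\to\infty$. After a translation in time, their norms tend to infinity on both half-lines. Proposition \ref{prop:PS} gives a limit of translates of $u_n(0)$; let $u_c$ be the solution with this initial value. Then $\En(u_c)\leq\En_c$. By Lemma \ref{lem:pert}, $u_c$ has infinite $X$ norm on both half-lines. So Proposition \ref{prop:PS} applies to $u_c(\cdot+t_n)$, for every sequence $t_n$.

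Choose $z(t)$ so that the mass of $u_c(t)$ in $B(z(t),1)$ is at least half of its supremum over all unit balls. If $u_c(t_n,\cdot+z_n)$ converges in $H^1$, the limit is nonzero by conservation of mass. It follows that $z(t_n)-z_n$ is bounded. We have proved the following.

\begin{theorem}\label{thm:crit}
If $\En_c<\infty$, there are a global solution $u_c\neq0$ of \eqref{ZK} and a path $z(t)=(x(t),y(t))$ such that $\{u_c(t,\cdot+z(t)):t\in\R\}$ is precompact in $H^1$.
\end{theorem}

\section{Rigidity}\label{sec:rig}

In this section $u=u_c$, and implicit constants may depend on $u$. The transverse stress density and its integral are the symmetric $2\times2$ matrices
\[
\Theta=\nabla_yu\otimes\nabla_yu+\kappa|u|^{\alpha+2}\,\mathrm{Id},\qquad
\Tm(t)=\int_{\R^3}\Theta(t,z)\,dz,\qquad\kappa=\frac12-\frac1{\alpha+2}.
\]
For a vector field $\phi(y)$ we write $\Theta:\nabla\phi=\sum_{i,j}\Theta_{ij}\partial_i\phi_j$. We begin with the consequences of compactness.

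\begin{lemma}\label{lem:comp}
The following hold.
\begin{enumerate}
\item There is $\gamma>0$ with $\gamma\,\mathrm{Id}\leq\Tm(t)\leq\gamma^{-1}\mathrm{Id}$ for all $t$.
\item $\sup_t\int_{|y-y(t)|\geq\rho}|\Theta|\,dz\to0$ as $\rho\to\infty$.
\item $\varrho(\delta):=\sup_t\big(\|Q_\delta u(t)\|_{H^1}+\delta\|\partial_x^{-1}\Pi_\delta u(t)\|_{L^2}\big)\to0$ as $\delta\to0$.
\item $\sup_{|t-s|\leq L}|y(t)-y(s)|<\infty$ for every $L>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the closure of the set in Theorem \ref{thm:crit}. It is compact, and $0\notin\mathcal K$ by conservation of mass. This gives (1) and (2). The operators $Q_\delta$ and $\delta\partial_x^{-1}\Pi_\delta$ are uniformly bounded, commute with translations, and tend to zero strongly. This gives (3).

By continuity of the flow, the functions $u(t,\cdot+z(s))$ with $|t-s|\leq L$ lie in a compact set. So there is $\rho=\rho(L)$ such that each of the balls $B(z(s),\rho)$ and $B(z(t),\rho)$ contains two thirds of the mass of $u(t)$. These balls intersect, which proves (4).
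\end{proof}

Next we show that the low $x$-frequencies of $u$ are as small as those of a rapidly decreasing function. We use the reduced Duhamel formula of \cite{TVZ}, in the way Killip and Visan \cite{KV} do for the Schr\"odinger equation.

\begin{lemma}\label{lem:low}
Let $\sigma=\min(1,\frac{5-\alpha}2)$, so that $\sigma>\frac12$. For all $t$, $\lambda$ and $\delta$,
\begin{equation}\label{low}
\|P_\lambda Q_\delta u(t)\|_{L^\infty}\lesssim\delta\langle\lambda\rangle^{-\sigma}.
\end{equation}
Consequently, for every bounded Lipschitz field $\phi:\R^2\to\R^2$ and almost every $t$,
\begin{equation}\label{flux}
\big|\langle\phi\cdot\nabla_yQ_\delta u,f(u)\rangle\big|\lesssim\delta\|\phi\|_{W^{1,\infty}}.
\end{equation}
\end{lemma}

\begin{proof}
Put $[g]=\|g\|_{L^1}+\sup_{h\neq0}|h|^{-\sigma}\|g(\cdot+h)-g\|_{L^1}$. Since the kernel of $P_\lambda$ has mean zero, $\|P_\lambda g\|_{L^1}\lesssim\langle\lambda\rangle^{-\sigma}[g]$. Also $[\phi g]\lesssim\|\phi\|_{W^{1,\infty}}[g]$.

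We claim that $\sup_t[f(u(t))]<\infty$. The $L^1$ norm is bounded because $2\leq\alpha+1\leq6$. Write $D_hu=u(\cdot+h)-u$. Then
\[
\|D_hf(u)\|_{L^1}\lesssim
\begin{cases}
\|u\|_{L^{2\alpha}}^\alpha\|D_hu\|_{L^2}&\text{if }\alpha\leq3,\\[2pt]
\|u\|_{L^6}^\alpha\|D_hu\|_{L^2}^{\sigma}\|D_hu\|_{L^6}^{1-\sigma}&\text{if }3<\alpha<4.
\end{cases}
\]
In both cases the right-hand side is $O(|h|^\sigma)$, which proves the claim.

Compactness and Lemma \ref{lem:decay}(4) imply that $\langle u(s),U(s)\psi\rangle\to0$ as $s\to\infty$, for every $\psi\in H^1$. Hence Duhamel's formula on $[t,s]$ gives, in the limit $s\to\infty$,
\[
P_\lambda(Q_\delta-Q_{\delta/2})u(t)=-\int_t^\infty\tilde P_\lambda(Q_\delta-Q_{\delta/2})\partial_xU(t-s)\,P_\lambda f(u(s))\,ds .
\]
By Lemma \ref{lem:decay}(3), this is $O(\delta\langle\lambda\rangle^{-\sigma})$ in $L^\infty$. Replacing $\delta$ by $2^{-j}\delta$ and summing over $j\geq0$ gives \eqref{low}.

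Finally, $f(u(t))\in L^2$ for almost every $t$. For such $t$, the left-hand side of \eqref{flux} is at most
\[
\sum_\lambda\|\nabla_yP_\lambda Q_\delta u\|_{L^\infty}\|\tilde P_\lambda(\phi f(u))\|_{L^1}
\lesssim\delta\|\phi\|_{W^{1,\infty}}\sum_\lambda\lambda\langle\lambda\rangle^{-2\sigma}.
\]
The dyadic sum converges since $2\sigma>1$.
\end{proof}

\subsection{A transverse Morawetz-type estimate}
The multiplier below does not depend on $x$. It therefore commutes with $\partial_x^{-1}$ and with $\Pi_\delta$, and the motion of $u$ in the $x$-direction plays no role.

\begin{prop}\label{prop:mor}
Let $\phi:\R^2\to\R^2$ be smooth and bounded, with bounded derivatives. For every bounded interval $J$ and every $\delta>0$,
\begin{equation}\label{mor}
\Big|\int_J\int_{\R^3}\Theta:\nabla\phi\,dz\,dt\Big|\lesssim
\Big(\frac{\varrho(\delta)}\delta+\delta|J|\Big)\|\phi\|_{W^{1,\infty}}
+|J|\Big(\varrho(\delta)\|\nabla\phi\|_{L^\infty}+\|\nabla^2\phi\|_{L^\infty}\Big).
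\end{equation}
\end{prop}

\begin{proof}
The operator $\mathcal A=\phi\cdot\nabla_y+\frac12\dv\phi$ is skew-symmetric and commutes with all Fourier multipliers in $x$. So $\partial_x^{-1}\Pi_\delta\mathcal A$ is symmetric. Define
\[
\mathcal V(t)=\tfrac12\langle\partial_x^{-1}\Pi_\delta\mathcal Au,u\rangle=-\tfrac12\langle\mathcal Au,\partial_x^{-1}\Pi_\delta u\rangle .
\]
By Lemma \ref{lem:comp}(3), $|\mathcal V(t)|\lesssim\delta^{-1}\varrho(\delta)\|\phi\|_{W^{1,\infty}}$. Since $\partial_tu=\partial_x(-\Delta u+f(u))$, we have, formally at first,
\[
-\mathcal V'(t)=\langle\Pi_\delta\mathcal Au,-\Delta u\rangle+\langle\Pi_\delta\mathcal Au,f(u)\rangle .
\]
The operator $\Pi_\delta\mathcal A$ is skew-symmetric, so only the commutators
\[
[\partial_{y_i},\mathcal A]=\partial_i\phi\cdot\nabla_y+\tfrac12\partial_i\dv\phi
\]
contribute to the first pairing. Thus
\begin{equation}\label{lin}
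\langle\Pi_\delta\mathcal Au,-\Delta u\rangle=\sum_{i,j}\int\partial_i\phi_j\,\partial_{y_j}\Pi_\delta u\,\partial_{y_i}u\,dz+\frac12\int\Pi_\delta u\,\nabla\dv\phi\cdot\nabla_yu\,dz .
\end{equation}
An integration by parts gives $\langle\mathcal Au,f(u)\rangle=\kappa\int\dv\phi\,|u|^{\alpha+2}\,dz$. Writing $\Pi_\delta=1-Q_\delta$, we arrive at
\begin{equation}\label{ident}
\begin{aligned}
-\mathcal V'(t)={}&\int\Theta:\nabla\phi\,dz-\sum_{i,j}\int\partial_i\phi_j\,\partial_{y_j}Q_\delta u\,\partial_{y_i}u\,dz-\frac12\int\dv\phi\,(Q_\delta u)f(u)\,dz\\
&+\frac12\int\Pi_\delta u\,\nabla\dv\phi\cdot\nabla_yu\,dz-\langle\phi\cdot\nabla_yQ_\delta u,f(u)\rangle .
\end{aligned}
\end{equation}
To justify \eqref{ident} after integration over $J$, carry out the computation up to \eqref{lin} for the smooth function $P_{\leq\lambda}u$, whose source term is $\partial_xP_{\leq\lambda}f(u)$. Then let $\lambda\to\infty$, using $u\in C(\overline J;H^1)$ and $f(u)\in L^2(J\times\R^3)$.

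The second and third terms on the right of \eqref{ident} are $O(\varrho(\delta)\|\nabla\phi\|_{L^\infty})$, by H\"older's inequality and $H^1\subset L^{\alpha+2}$. The fourth is $O(\|\nabla^2\phi\|_{L^\infty})$, and the last is bounded by \eqref{flux}. Integrating over $J$ gives \eqref{mor}.
\end{proof}

\subsection{Extinction of the minimal element}
The vector field that we shall use is not the gradient of a convex function. For this reason positivity of $\Tm$ is not enough, and we first find intervals on which $\Tm$ is nearly constant on average. Let $\Tm_J=|J|^{-1}\int_J\Tm(t)\,dt$, and let $|\cdot|$ be the Euclidean norm on matrices.

\begin{lemma}\label{lem:avg}
For every $\eps>0$ there is $L\geq1$ with the following property. There are arbitrarily long intervals $J$, divided into intervals $J_1,\dots,J_n$ of a common length in $[L,2L]$, such that
\begin{equation}\label{avg}
\frac1n\sum_{l=1}^n|\Tm_{J_l}-\Tm_J|\leq\eps .
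\end{equation}
\end{lemma}

\begin{proof}
The function $S(L)=\sup_{|J|\geq L}|\Tm_J|^2$ is bounded and nonincreasing. Let $S_\infty$ be its limit, and fix $L\geq1$ with $S(L)\leq S_\infty+\eps^2/2$. There are arbitrarily long intervals $J$ with $|\Tm_J|^2\geq S_\infty-\eps^2/2$. Divide such an interval as in the statement. Since $\Tm_J$ is the mean of the $\Tm_{J_l}$,
\[
\frac1n\sum_l|\Tm_{J_l}-\Tm_J|^2=\frac1n\sum_l|\Tm_{J_l}|^2-|\Tm_J|^2\leq\eps^2 .
\]
The Cauchy--Schwarz inequality gives \eqref{avg}.
\end{proof}

We can now reach a contradiction. Below, $C$ and the implicit constants depend only on $u$. Fix $\eps\in(0,1)$, take $L$ from Lemma \ref{lem:avg}, and let $R\geq1/\eps$ be a radius to be chosen. Let $J$ be one of the intervals of that lemma and put $T=|J|$, so that $n\leq T$. Pick $t_l\in J_l$ and set $y_l=y(t_l)$.

Apply Lemma \ref{lem:cover} to the points $y_1,\dots,y_n$ and the radius $R$, and let $\psi$ be the resulting field. Fix a smooth probability density $\zeta$ supported in the unit disc, let $\zeta_R=R^{-2}\zeta(\cdot/R)$, and define
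\[
\phi=\Tm_J^{-1}(\psi*\zeta_R).
\]
By Lemma \ref{lem:comp}(1) and Lemma \ref{lem:cover},
\begin{equation}\label{phi}
\|\phi\|_{W^{1,\infty}}\lesssim R\sqrt T,\qquad\|\nabla\phi\|_{L^\infty}\lesssim1,\qquad\|\nabla^2\phi\|_{L^\infty}\lesssim R^{-1}.
\end{equation}
Moreover,
\begin{equation}\label{pos}
\Tm_J:\nabla\phi(y_l)=\big((\dv\psi)*\zeta_R\big)(y_l)\geq1\qquad(1\leq l\leq n).
\end{equation}

Let $t\in J_l$. By Lemma \ref{lem:comp}(4), $|y(t)-y_l|\leq C_L$, with $C_L$ depending only on $u$ and $L$. Splitting the integral at $|y-y(t)|=\sqrt R$ and using \eqref{phi}, we find
\[
\Big|\int\Theta:\nabla\phi\,dz-\Tm(t):\nabla\phi(y_l)\Big|\lesssim\frac{\sqrt R+C_L}R+\int_{|y-y(t)|\geq\sqrt R}|\Theta|\,dz .
\]
By Lemma \ref{lem:comp}(2), we can fix $R=R(\eps,L)$, independently of $J$, so that the right-hand side is at most $\eps$. Integrating over $J$ and using \eqref{avg} and \eqref{pos}, we get
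\begin{equation}\label{lower}
\int_J\int\Theta:\nabla\phi\,dz\,dt\geq\frac Tn\sum_{l=1}^n\Tm_{J_l}:\nabla\phi(y_l)-C\eps T\geq(1-C\eps)T .
\end{equation}

Now apply Proposition \ref{prop:mor} with $\delta=\eps/(R\sqrt T)$. By \eqref{phi} and $R^{-1}\leq\eps$,
\begin{equation}\label{upper}
\int_J\int\Theta:\nabla\phi\,dz\,dt\leq CT\Big(\frac{R^2}\eps\varrho(\delta)+\eps+\varrho(\delta)\Big).
\end{equation}
Keep $\eps$, $L$ and $R$ fixed, and let $T\to\infty$ along the intervals of Lemma \ref{lem:avg}. Then $\delta\to0$, and so $\varrho(\delta)\to0$. Comparing \eqref{lower} with \eqref{upper} gives $1\leq C\eps$, which is false for small $\eps$.

Thus the solution of Theorem \ref{thm:crit} does not exist, and $\En_c=\infty$. In view of Theorem \ref{thm:small}, this proves Theorem \ref{main}.\qed

\appendix

\section{A covering lemma}

The next statement is a discrete form of the planar construction in \cite{ACP}. We include its proof.

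\begin{lemma}\label{lem:cover}
Given $n$ points of $\R^2$ and $R>0$, there is a Lipschitz field $\psi:\R^2\to\R^2$ with
\[
\|\psi\|_{L^\infty}\leq8R\sqrt n,\qquad\|\nabla\psi\|_{L^\infty}\leq2,
\]
such that $\dv\psi\geq1$ almost everywhere on each disc of radius $R$ centred at one of the points.
\end{lemma}

\begin{proof}
Denote the coordinates by $(s_1,s_2)$. Order the points by setting $s\preceq s'$ when $s_1'-s_1\geq|s_2'-s_2|$. Remove chains with at least $\sqrt n$ elements for as long as possible; this happens at most $\sqrt n$ times. Classify each remaining point by the length of the longest remaining chain ending at it. This splits the remaining points into at most $\sqrt n$ antichains. A chain lies on the graph of a $1$-Lipschitz function of $s_1$, and an antichain lies on the graph of a $1$-Lipschitz function of $s_2$.

Let $h_1,\dots,h_\nu$, with $\nu\leq\sqrt n$, be the functions of $s_1$ so obtained. The discs centred at points of the chains are contained in the strips $|s_2-h_i(s_1)|\leq2R$. Rearranging the values pointwise preserves the Lipschitz constant and the union of the strips, so we may assume $h_1\leq\dots\leq h_\nu$. Define $1$-Lipschitz functions by
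\[
g_1=h_1-2R,\qquad g_{i+1}=\max(h_{i+1}-2R,\ g_i+4R).
\]
The strips $g_i<s_2<g_i+4R$ are disjoint. By induction on $i$,
\[
[h_i-2R,\,h_i+2R]\subset[h_i-2R,\,g_i+4R]\subset\bigcup_{l\leq i}[g_l,\,g_l+4R],
\]
so their closures cover the original strips. Set
\[
\psi_2(s)=\sum_{i=1}^\nu\min\big\{(s_2-g_i(s_1))_+,\,4R\big\}.
\]
Then $0\leq\psi_2\leq4R\sqrt n$. Almost everywhere, $\partial_2\psi_2$ is the indicator function of the union of the new strips, and $|\partial_1\psi_2|\leq1$ because they are disjoint. Define $\psi_1$ in the same way from the antichains, with the coordinates exchanged. The field $\psi=(\psi_1,\psi_2)$ has the required properties.
\end{proof}

\section{Decay property}

Estimates closely related to (1) below are due to Linares and Saut \cite{LS}. We use van der Corput's lemma and the method of stationary phase as in \cite[Chapter VIII]{Stein}.

\begin{lemma}\label{lem:decay}
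The following hold.
\begin{enumerate}
\item $\|\partial_xU(t)\varphi\|_{L^\infty}\lesssim|t|^{-4/3}\|\varphi\|_{L^1}$ for Schwartz functions $\varphi$.
\item $\|P_1U(t)\varphi\|_{L^\infty}\lesssim\langle t\rangle^{-1}\log(2+|t|)\|\varphi\|_{L^1}$.
\item The kernel $K(t)$ of $\tilde P_\lambda(Q_\delta-Q_{\delta/2})\partial_xU(t)$ satisfies $\int_\R\|K(t)\|_{L^\infty}dt\lesssim\delta$, uniformly in $\lambda$ and $\delta$.
\item Let $\psi\in H^1$ and $2<p\leq6$. Then $\|U(t)\psi\|_{L^p}\to0$ as $|t|\to\infty$. Moreover, $(U(t_n)\psi)(\cdot+z_n)\rightharpoonup0$ in $H^1$ whenever $|t_n|+|z_n|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Computing the Gaussian integral in $\eta$, we see that the kernel of $Q_M\partial_xU(t)$ is a constant multiple of
\[
\frac1t\int_\R e^{i\Phi(\xi)}\chi(\xi/M)\,d\xi,\qquad\Phi(\xi)=x\xi+t\xi^3-\frac{|y|^2}{4t\xi}.
\]
We have $|\Phi'''|=6|t|+\frac{3|y|^2}{2|t|\xi^4}\geq6|t|$. Van der Corput's lemma on each half-line bounds the integral by $C|t|^{-1/3}$, uniformly in $M$. Let $M\to\infty$.

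(2) For fixed $\xi$, the $\eta$-integral in the kernel is $O(\min(1,|t\xi|^{-1}))$, by the dispersive estimate for the planar Schr\"odinger equation. Integrate over $|\xi|\leq2$.

(3) If $\lambda\leq100\delta$, the size of the frequency support and (1) give $\|K(t)\|_{L^\infty}\lesssim\min(\delta^4,|t|^{-4/3})$. The integral of this function is $O(\delta)$.

If $\lambda>100\delta$, replace $(\xi,\eta)$ by $(\delta\xi,\lambda\eta)$. The amplitude becomes $\delta^2\lambda^2$ times a function with uniformly bounded derivatives, supported where $\frac12\leq|\xi|\leq2$ and $\frac15\leq|\eta|\leq4$. Up to linear terms, the phase is
\[
t\delta\lambda^2\big(\xi|\eta|^2+\epsilon\xi^3\big),\qquad\epsilon=\delta^2/\lambda^2<10^{-4}.
\]
The Hessian determinant of $\xi|\eta|^2+\epsilon\xi^3$ is $8\xi(3\epsilon\xi^2-|\eta|^2)$, which is bounded away from zero on the support. Stationary phase gives $\|K(t)\|_{L^\infty}\lesssim\delta^2\lambda^2\langle t\delta\lambda^2\rangle^{-3/2}$. Again the integral is $O(\delta)$.

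(4) Functions of the form $\partial_x\varphi$, with $\varphi$ Schwartz, are dense in $H^1$. For them the $L^p$ decay follows from (1) and interpolation with $L^2$. The general case follows by Sobolev embedding. This gives the weak convergence along subsequences with $|t_n|\to\infty$. Along subsequences with $t_n$ bounded, the functions $U(t_n)\psi$ lie in a compact set and $|z_n|\to\infty$, and the conclusion follows as well.
\end{proof}

\end{document}
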